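\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{Horizon instability of extremal Kerr and Kerr--Newman black holes under every nontrivial perturbation from afar}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the wave equation on extremal Kerr--Newman black holes and the Teukolsky equation of integer spin on extremal Kerr, with smooth compactly supported data that vanish near the event horizon. We prove that the Aretakis instability, known for generic data, occurs for every nonzero solution: there is an integer $n$ such that for all $k\ge n$ the $k$-th transversal derivative fails to be $O(v^{k-n})$ along the horizon. We also prove that on extremal Kerr the growth rates predicted by Casals, Gralla and Zimmerman hold as lower bounds along sequences of times, outside a closed subspace of data of infinite codimension. No decay or integrability of the solution is assumed.
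\end{abstract}

\section{Introduction}

A black hole is called extremal if the surface gravity of its event horizon vanishes. The red-shift effect, which damps waves near a subextremal horizon, is then absent. Aretakis discovered that this causes an instability: derivatives of a scalar wave transversal to the horizon grow without bound as the advanced time $v$ tends to infinity \cite{Ar1,Ar2}. Lucietti and Reall extended his argument to electromagnetic and gravitational perturbations of extremal Kerr \cite{LR}.

These proofs rest on charges that are conserved along the horizon, and they need one of the charges to be nonzero. If the perturbation comes from afar, that is, if its initial data are supported away from the horizon, then all the charges vanish.

Numerical computations indicated that the instability persists for such data and appears in higher derivatives \cite{LMRT}. Aretakis confirmed this by constructing unstable scalar waves with data far from the horizon \cite{Ar3}. As he notes there, the argument shows that the stable data have positive codimension. Precise asymptotics on extremal Reissner--Nordstr\"om were later found in \cite{AAG}. They imply blow-up when certain constants computed from the data are nonzero.

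On extremal Kerr the non-axisymmetric waves are more unstable. Using matched asymptotic expansions, Casals, Gralla and Zimmerman \cite{CGZ} predicted that for generic data from afar the $k$-th transversal derivative grows like $v^{k-1/2}$ for a scalar wave and like $v^{k+3/2}$ for the curvature component $\Psi_4$; see also \cite{CZ,GZ}. In the scalar case, Gajic \cite{Gaj} derived the corresponding late-time behaviour under a global integrability assumption. Without that assumption he showed that, outside a set of data of infinite codimension, either the first derivative grows like $v^{1/2}$ along a sequence of times or the integrability fails. Recent instability results concern strongly charged extremal Kerr--Newman black holes \cite{FGW} and charged scalar fields \cite{Gaj2}.

Each of these theorems allows an exceptional set of data. The leading coefficients can indeed be removed, for instance by differentiating a solution repeatedly along the Killing field that generates the horizon. This leaves open whether a sufficiently well tuned perturbation from afar can escape the instability altogether.

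We show that it cannot. Theorem \ref{main} states that every nonzero solution with data from afar has unbounded transversal derivatives, and that each further derivative gains a power of $v$. It covers scalar waves on the whole extremal Kerr--Newman family, including Reissner--Nordstr\"om, and electromagnetic and gravitational perturbations of extremal Kerr. Theorem \ref{rates} and Corollary \ref{generic} establish the non-axisymmetric rates of \cite{CGZ} as lower bounds along sequences of times, for every integer spin and with no a priori assumption. Upper bounds are not considered.

As in \cite{CGZ,Leaver}, we use the Laplace transform and separation of variables. Boundedness of all transversal derivatives forces an integral of the data against an outgoing solution to vanish to infinite order at one frequency. The outgoing solution branches at frequency zero (cf.\ \cite{CZ,CLMR,Leaver}), whereas the transformed data are entire. Continuation to another sheet therefore gives a second, independent relation for the same data. Janno \cite{Janno} used continuation to further sheets in this way to obtain additional equations in an inverse source problem for fractional diffusion. Here the two relations confine the solution to a bounded region of space, and this forces it to vanish.

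We know of no earlier result that gives horizon instability for all nonzero data from afar, or of an unconditional proof of the rate $v^{3/2}$ for $\Psi_4$.

\section{Formulation of problems}

Let $M>0$ and $|a|\le M$. We consider the extremal Kerr--Newman spacetime of mass $M$, specific angular momentum $a$ and squared charge $M^2-a^2$, in ingoing coordinates $(v,r,\theta,\phi)$. Throughout the paper $x=r-M$. The future event horizon is $\{r=M\}$.

Fix $s\in\Z$. For functions of spin weight $s$ we define
\begin{align}
\T\psi={}&a^2\sin^2\!\theta\,\partial_v^2\psi+2(r^2+a^2)\partial_v\partial_r\psi+x^2\partial_r^2\psi
+2a(\partial_v+\partial_r)\partial_\phi\psi \nonumber\\
&+2\big[(1-2s)r-ias\cos\theta\big]\partial_v\psi+2(1-s)x\,\partial_r\psi-\Oo\psi, \label{T}
\end{align}
where
$$
\Oo=-\frac1{\sin\theta}\partial_\theta\sin\theta\,\partial_\theta-\frac{1}{\sin^2\theta}\partial_\phi^2
-\frac{2is\cos\theta}{\sin^2\theta}\partial_\phi+s^2\cot^2\theta+s .
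$$
The principal symbol of $\T$ is the inverse metric multiplied by $\rho^2=r^2+a^2\cos^2\theta$. If $s=0$ then $\T=\rho^2\Box$. If $|a|=M$ then $\T$ is the Teukolsky operator in a frame regular at the horizon \cite[eq.\ (3)]{LR}. In that case $s=\pm1$ corresponds to electromagnetic fields, $s=2$ to the perturbation of $\Psi_0$, and $s=-2$ to the perturbation of $\Psi_4$ times a nonvanishing background factor. The proofs apply to all $a$ and $s$ as above.

Put $\tau=v-r$. Its level sets are spacelike and cross the horizon. The direct problem is
\begin{align}
&\T\psi=0\quad\mbox{in }\ \mathcal D=\{\tau\ge0,\ r\ge M\},\label{e1}\\
&\psi=g_0,\quad \partial_v\psi=g_1\quad\mbox{on }\ \{\tau=0\}.\label{e2}
\end{align}
We call $(g_0,g_1)$ {\it data from afar} if they are smooth and
\begin{equation}\label{afar}
{\rm supp}\,(g_0,g_1)\subset\{r_1\le r\le r_2\}\quad\mbox{for some }\ M<r_1<r_2<\infty .
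\end{equation}
We write $x_j=r_j-M$. The field $\partial_r$ is transversal to the horizon and invariant under translations of $v$. The quantities of interest are
$$
N_k(v)=\|\partial_r^k\psi(v,M,\cdot)\|_{L_2(\Sph)},\qquad v\ge M,\quad k=0,1,2,\ldots
$$
We address two problems.

\medskip\noindent
P1: Find all data from afar for which every $N_k$ is bounded.

\medskip\noindent
P2: On extremal Kerr, show that for generic data from afar $N_k$ reaches the size $v^{k-s-1/2}$, without assumptions on the global behaviour of $\psi$.

\medskip
Section \ref{secspaces} collects the facts needed about the angular operator. In Section \ref{secdirect} the direct problem is reduced to ordinary differential equations. Both problems are solved in Section \ref{secinst}.

\section{Functional spaces}\label{secspaces}

Functions of spin weight $s$ are sections of a real-analytic Hermitian line bundle over $\Sph$. The space of square integrable sections is the orthogonal sum of the spaces $H_m$, $m\in\Z$, on which $\partial_\phi=im$. We denote its norm by $\|\cdot\|$ and the orthogonal projection onto $H_m$ by $\Pi_m$.

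The operator $\Oo$ is self-adjoint on $H_m$ and has compact resolvent. Its eigenvalues are simple and equal to
$$
\lambda_l=(l+s)(l+1-s)\ge0,\qquad l\ge l_0:=\max\{|m|,|s|\}.
$$
For $\sigma\in\C$ we define on $H_m$
$$
A(\sigma)=\Oo-a^2\sigma^2\sin^2\theta+2ias\sigma\cos\theta .
$$
An {\it eigenpair} $(\Lambda,P)$ of $A(\sigma)$ consists of an algebraically simple eigenvalue $\Lambda$ and its Riesz projection $P$. The range of $P$ is spanned by one smooth section.

If $\sigma\in i\R$ then $A(\sigma)$ is self-adjoint. Its eigenvalues are simple, because the eigenvalue equation has only one solution regular at $\theta=0$, up to a factor. We denote the eigenpairs, in increasing order, by $(\Lambda_l(\sigma),P_l(\sigma))$, $l\ge l_0$. By analytic perturbation theory \cite[Ch.\ VII]{Kato}, each of them extends holomorphically to a neighbourhood of $i\R$. Note that $\Lambda_l(0)=\lambda_l$.

\begin{lemma}\label{ang}
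For each $m$ there is a countable set $Z\subset\C\setminus i\R$ with the following properties.
\begin{description}
\item{\rm (i)} Let $l\ge l_0$ and $C>0$. Starting near $\sigma=0$, the eigenpair $(\Lambda_l,P_l)$ can be continued analytically along a path in $\{\re\sigma>0\}$ to a point with $\re\sigma>C$.
\item{\rm (ii)} If $\sigma\notin Z$, then every eigenpair of $A(\sigma)$ is an analytic continuation of some $(\Lambda_l,P_l)$ from $\sigma=0$. If moreover $w\in H_m$ and $Pw=0$ for all these eigenpairs, then $w=0$.
\end{description}
\end{lemma}

\noindent{\it Proof}. Fix a positive integer $R$ and let $K$ bound $\|A(\sigma)-\Oo\|$ on the disc $|\sigma|<R$. Let $N\ge l_0$ satisfy $N+1\ge2K$. Since $\lambda_{N+1}-\lambda_N=2(N+1)$, a Neumann series gives
\begin{equation}\label{res}
\|(A(\sigma)-\Lambda)^{-1}\|\le\frac2{N+1}\qquad\mbox{for }\ |\Lambda|=\lambda_N+N+1,\ |\sigma|<R .
\end{equation}
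The Riesz projection associated with this circle is thus holomorphic in $\sigma$ and has finite rank. The eigenvalues inside the circle are the roots of a monic polynomial with coefficients holomorphic in the disc. For imaginary $\sigma$ these roots are the distinct numbers $\Lambda_{l_0},\ldots,\Lambda_N$. Hence the discriminant vanishes only on a discrete subset $Z_{R,N}$ of the disc, disjoint from $i\R$. The corresponding eigenpairs continue along every path in the disc that avoids $Z_{R,N}$.

Let $Z$ be the union of the sets $Z_{R,N}$. A disc or a half-disc stays connected when a discrete set is removed. This proves (i) and the first part of (ii). If $Pw=0$ for all eigenpairs, then $(A(\sigma)-\Lambda)^{-1}w$ is an entire function of $\Lambda$. By \eqref{res} with $N\to\infty$ and the maximum principle it vanishes, so $w=0$. \hfill$\Box$

\section{Direct problem}\label{secdirect}

We need only the following standard consequences of the energy inequality.

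\begin{theorem}\label{direct}
\begin{description}
\item{\rm (i)} For data from afar, the problem \eqref{e1}, \eqref{e2} has a unique smooth solution. It is supported in $\{r_1-2\tau\le r\le r_2+2\tau\}$. For each $k$ there is $c_k>0$ such that its derivatives of order at most $k$ are $O(e^{c_k\tau})$, uniformly in $\mathcal D$.
\item{\rm (ii)} There is $c_*>0$ with the following property. Let $\re\sigma>c_*$, and let $w$ be independent of $v$ and of class $C^2$ for $r\ge M$. If $\T(e^{\sigma v}w)=0$, and $e^{\sigma r}w$ and its first derivatives decay exponentially as $r\to\infty$, then $w=0$.
\item{\rm (iii)} A smooth solution of \eqref{e1} that is supported in $\{r_1\le r\le r_2\}$ and vanishes for large $\tau$ is zero.
\end{description}
\end{theorem}

The proof is given in the Appendix.

\medskip
In the coordinates $(\tau,r,\theta,\phi)$ we have $\T=T_2\partial_\tau^2+T_1\partial_\tau+T_0$, where $T_j$ is an operator of order $2-j$ in the remaining variables and
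$$
T_2=a^2\sin^2\theta-2(r^2+a^2)+x^2<0 .
$$
Define
\begin{equation}\label{lap}
\Psi(\sigma,r,\cdot)=\int_r^\infty e^{-\sigma v}\psi(v,r,\cdot)\,dv,\qquad
F(\sigma)=e^{-\sigma r}\big[T_2(\sigma g_0+g_1)+T_1g_0\big].
\end{equation}
The function $F$ is entire in $\sigma$ and supported in $\{x_1\le x\le x_2\}$.

For $m\in\Z$ and $\sigma,\Lambda\in\C$ we introduce
\begin{align}
&\omega_m=\frac{am}{M^2+a^2},\qquad \sigma_m=-i\omega_m,\qquad \kappa=2(M^2+a^2)(\sigma-\sigma_m),\label{kappa}\\
&b(k)=k(k+1-2s)+2M\sigma(2k+1-2s)+2iam\sigma-\Lambda,\label{b}\\
&L=b(D)+\kappa x^{-1}D+2\sigma x(D+1-2s),\qquad D=x\partial_x .\label{L}
\end{align}
Observe that $\re\kappa>0$ if and only if $\re\sigma>0$.

\begin{lemma}\label{sep}
Let $k\ge2$ and $\re\sigma>c_k$. Let $(\Lambda,P)$ be an eigenpair of $A(\sigma)$ on $H_m$, and put $u=P\Pi_m\Psi$, $f=P\Pi_mF$. Then $u$ is of class $C^k$ for $x\ge0$, the function $e^{\sigma x}u$ and its derivative decay exponentially as $x\to\infty$, and
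\begin{equation}\label{ode}
Lu=f .
\end{equation}
Moreover, $\partial_x^ju(0)=PU_j(\sigma)$ for $j\le k$, where
\begin{equation}\label{Uk}
U_j(\sigma)=\int_M^\infty e^{-\sigma v}\,\Pi_m\partial_r^j\psi(v,M,\cdot)\,dv .
\end{equation}
\end{lemma}

\noindent{\it Proof}. The function $e^{\sigma r}\Psi$ is the Laplace transform of $\psi$ with respect to $\tau$. Only times $\tau\ge(r-r_2)/2$ contribute to it, so regularity and decay follow from Theorem \ref{direct}\,(i). Transforming \eqref{e1}, \eqref{e2} we get $\T(e^{\sigma v}\Psi)=e^{\sigma v}F$. By \eqref{T}, the operator $e^{-\sigma v}\T e^{\sigma v}$ acts on $H_m$-valued functions of $x$ as
$$
x^2\partial_x^2+\big[2(r^2+a^2)\sigma+2iam+2(1-s)x\big]\partial_x+2iam\sigma+2(1-2s)r\sigma-A(\sigma).
$$
Applying $P$ and substituting $r=M+x$ gives \eqref{ode}. Finally, $\psi$ vanishes near the sphere $\{\tau=0,\,r=M\}$. Hence differentiation of $\Psi$ at $r=M$ produces no boundary terms. \hfill$\Box$

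\medskip
The transpose of $L$ with respect to the measure $dx/x$ is
$$
L^t=b(-D)-\kappa x^{-1}(D-1)-2\sigma x(D+2s).
$$
Direct differentiation verifies the Green identity
\begin{equation}\label{green}
\begin{split}
&h\,Lu-u\,L^th=D\,B(u,h),\\
&B(u,h)=h\,Du-u\,Dh+\big(4M\sigma+1-2s+\kappa x^{-1}+2\sigma x\big)uh .
\end{split}
\end{equation}

\section{Instability along the horizon}\label{secinst}

\subsection{Preliminary results}

One model operator describes both ends of the half-line. Let $q(k)=k^2+q_1k+q_0$, $\mu\in\Z$ and $\lambda,\eta\in\C$, and put
\begin{equation}\label{model}
\mathcal K=q(E)+\lambda z^{-1}E+\eta z(E+\mu),\qquad E=z\partial_z .
\end{equation}
Then
\begin{align}
L&=\mathcal K&&\mbox{for }\ z=x,\ \ q=b,\ \ \mu=1-2s,\ \ (\lambda,\eta)=(\kappa,2\sigma),\label{caseH}\\
x^{2s}L^tx^{-2s}&=\mathcal K&&\mbox{for }\ z=\tfrac1x,\ \ q=b(\cdot+2s),\ \ \mu=1+2s,\ \ (\lambda,\eta)=(2\sigma,\kappa).\label{caseI}
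\end{align}
The substitution $y=z/\lambda$, $\varepsilon=\lambda\eta$ turns the equation $\mathcal KY=0$ into
\begin{equation}\label{Yeq}
\big[q(E)+y^{-1}E+\varepsilon y(E+\mu)\big]Y=0,\qquad E=y\partial_y .
\end{equation}
This equation has the formal solution
\begin{equation}\label{formal}
\sum_{k\ge0}\frac{d_k}{k!}(-y)^k,\qquad d_0=1,\quad d_{k+1}=q(k)d_k-\varepsilon k(k-1+\mu)d_{k-1},
\end{equation}
where $d_{-1}=0$.

\begin{lemma}\label{Ylem}
Equation \eqref{Yeq} has a solution $Y$ on the Riemann surface of $\log y$ with the following properties.
\begin{description}
\item{\rm (i)} The series \eqref{formal} is the asymptotic expansion of $Y$ as $y\to0$ in $|\arg y|\le\pi$. A solution that is bounded as $y\to0$ along a ray with $|\arg y|<\pi/2$ is a multiple of $Y$.
\item{\rm (ii)} $Y$ is jointly holomorphic in $\log y$ and $(q_1,q_0,\varepsilon)\in\C^3$.
\item{\rm (iii)} If the series \eqref{formal} has radius of convergence zero, then $Y(y)$ and $Y(ye^{-2\pi i})$ are linearly independent.
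\end{description}
\end{lemma}

\noindent{\it Proof}. In the variable $\zeta=1/y$ the equation reads
$$
Y''-\Big(1+\frac{q_1-1}\zeta+\frac\varepsilon{\zeta^2}\Big)Y'+V(\zeta)Y=0,\qquad V=\frac{q_0}{\zeta^2}+\frac{\varepsilon\mu}{\zeta^3}.
$$
Infinity is an irregular singular point of rank one, with characteristic values $0$ and $1$. By \cite[Ch.\ 7, Theorems 2.1 and 2.2]{Olver}, one solution has the expansion \eqref{formal} in every closed subsector of $|\arg\zeta|<3\pi/2$, and another behaves like $e^\zeta\zeta^{q_1-1}$ on the rays with $|\arg\zeta|<\pi/2$. This gives (i).

Put $w(\zeta)=e^{-\zeta+\varepsilon/\zeta}\zeta^{1-q_1}$ and consider, for real $\zeta\ge\zeta_0$, the equation
$$
Y(\zeta)=1-\int_\zeta^\infty\!\int_t^\infty\frac{w(t')}{w(t)}V(t')Y(t')\,dt'\,dt .
$$
For parameters in a bounded set, the inner integral is at most $Ct^{-2}\sup|Y|$. If $\zeta_0$ is large, successive approximations therefore converge uniformly in $\zeta$ and in the parameters. Their limit solves the differential equation and tends to $1$, so it is the solution from (i). Its Cauchy data at $\zeta_0$ are holomorphic in the parameters, and (ii) follows.

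Suppose that $Y(ye^{-2\pi i})=cY(y)$. Letting $y\to0$ along $\arg y=\pi$ we get $c=1$. Then $Y$ is single-valued and bounded near $0$, hence holomorphic there, and \eqref{formal} is its Taylor series. This proves (iii). \hfill$\Box$

\begin{lemma}\label{growth}
Let $G(z)=Y(z/\lambda)$, where $\varepsilon=\lambda\eta$ and $0<|\lambda|\le1$. Let $q_1$, $q_0$, $\eta$ and $\arg\lambda$ vary in bounded sets.
\begin{description}
\item{\rm (i)} There is $C$ such that $|G(1)|+|EG(1)|\le C|\lambda|^{-C}$.
\item{\rm (ii)} Assume in addition that $\lambda>0$ and that the coefficients of $q$ differ by $O(\lambda)$ from those of a fixed polynomial with distinct roots. If $\gamma$ is the largest real part of these roots, then $|G(1)|+|EG(1)|\le C\lambda^{-\gamma}$.
\end{description}
\end{lemma}

\noindent{\it Proof}. The vector $X=(G,EG)$ satisfies
$$
\frac{dX}{d\log z}=\begin{pmatrix}0&1\\-q_0-\eta\mu z&\ -q_1-\lambda/z-\eta z\end{pmatrix}X .
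$$
By Lemma \ref{Ylem}\,(ii) it is bounded at $z=\lambda$. The matrix is bounded for $|\lambda|\le|z|\le1$. Join $\lambda$ to the unit circle radially and then follow the circle to $z=1$. In the variable $\log z$ this path has length $\log(1/|\lambda|)+|\arg\lambda|$, so Gronwall's inequality gives (i).

In case (ii) the matrix equals $\mathcal A+O(\lambda/z+z)$ for $\lambda\le z\le1$. Here $\mathcal A$ is constant and its eigenvalues are the two distinct roots, so $\|e^{t\mathcal A}\|\le Ce^{\gamma t}$ for $t\ge0$. Since $\int_\lambda^1(\lambda/z+z)\,dz/z\le2$, variation of constants and Gronwall's inequality give (ii). \hfill$\Box$

\medskip
From now on $Y$ and $d_k$ refer to the parameters \eqref{caseH}, while $\widetilde Y$ and $\widetilde d_k$ refer to \eqref{caseI}. In both cases $\varepsilon=2\sigma\kappa$. For $\re\sigma>0$ and an eigenpair $(\Lambda,P)$ we define, with the principal values of $\arg\sigma$ and $\arg\kappa$,
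\begin{align}
&R(x)=Y\Big(\frac x\kappa\Big),\qquad h(x)=x^{-2s}\,\widetilde Y\Big(\frac1{2\sigma x}\Big),\label{Rh}\\
&W=B(R,h),\qquad I=\int_0^\infty h\,P\Pi_mF\,\frac{dx}x\in H_m .\label{WI}
\end{align}
We have $LR=0$ and $L^th=0$, so $W$ does not depend on $x$. Further, let $h_1$ and $h_2$ be the solutions of $L^th_j=0$ for which $(h_j,Dh_j)$ equals $(1,0)$ and $(0,1)$, respectively, at $x=1$. They are entire in $(\sigma,\Lambda)$. Put
\begin{equation}\label{J}
J_j=\int_0^\infty h_j\,P\Pi_mF\,\frac{dx}x,\qquad\mbox{so that}\qquad I=h(1)J_1+Dh(1)J_2 .
\end{equation}

By the {\it mode} $(l,m)$ we mean the choice $(\Lambda,P)=(\Lambda_l(\sigma),P_l(\sigma))$ on $H_m$. This eigenpair is holomorphic in a convex open neighbourhood $\mathcal V$ of the segment $[0,\sigma_m]$. For a given mode, $d_k$, $\widetilde d_k$, $J_1$ and $J_2$ are holomorphic functions of $\sigma\in\mathcal V$, and $W$ and $I$ are holomorphic in $\mathcal V_+=\mathcal V\cap\{\re\sigma>0\}$. If $am\ne0$ then $\sigma_m\neq0$, and $h$ and $I$ extend holomorphically to a neighbourhood of $\sigma_m$.

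\begin{lemma}\label{key}
Let $k\ge0$ and assume that $N_k$ grows at most polynomially. Then for every mode
\begin{equation}\label{basic}
d_k(\sigma)\,I(\sigma)=-(-\kappa)^k\,W(\sigma)\,P_l(\sigma)U_k(\sigma),\qquad\sigma\in\mathcal V_+ .
\end{equation}
\end{lemma}

\noindent{\it Proof}. First let $\re\sigma$ be large and let $(\Lambda,P)$ be any eigenpair. The function $u$ of Lemma \ref{sep} is bounded and satisfies $Lu=0$ on $(0,x_1)$. By Lemma \ref{Ylem}\,(i), $u=R\,u(0)$ there, and consequently
$$
PU_k=\partial_x^ku(0)=(-\kappa)^{-k}d_k\,u(0).
$$
As $x\to\infty$, the functions $u$, $Du$ decay exponentially and $h$, $Dh$ grow at most polynomially. Integrating \eqref{green} from a point of $(0,x_1)$ to infinity, we obtain $I=-Wu(0)$. The two relations give \eqref{basic} for this eigenpair.

By assumption, $U_k$ is holomorphic for $\re\sigma>0$. Hence both sides of \eqref{basic} continue analytically from $\mathcal V_+$ along the path of Lemma \ref{ang}\,(i). They agree near its end point, and so they agree in $\mathcal V_+$. \hfill$\Box$

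\begin{lemma}\label{coef}
The following statements hold for every mode.
\begin{description}
\item{\rm (i)} If $am\ne0$, then $d_k(\sigma_m)\ne0$ for all $k$.
\item{\rm (ii)} Each of the functions $d_k$, $\widetilde d_k$ has at most a simple zero at $\sigma=0$.
\item{\rm (iii)} For all small $\sigma>0$, the series $\sum_k\widetilde d_k(-y)^k/k!$ has radius of convergence zero.
\end{description}
\end{lemma}

\noindent{\it Proof}. (i) At $\sigma=\sigma_m$ we have $\varepsilon=0$, so $d_k=b(0)\cdots b(k-1)$. Since $\Lambda_l(\sigma_m)$ is real, \eqref{b} gives $\im b(j)=-2M\omega_m(2j+1-2s)$. This is nonzero for every integer $j$.

(ii) We treat both cases together and write $d_k$ for either sequence. Thus $q=b(\cdot+\delta)$ with $\delta=0$ or $\delta=2s$. A dot denotes the derivative with respect to $\sigma$ at $0$. At $\sigma=0$ the polynomial $q$ equals
$$
q^0(k)=(k+\delta-s-l)(k+\delta-s+l+1).
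$$
Since $l\ge|s|$, its only nonnegative zero is the integer $j=l+s-\delta$. Therefore $d_k(0)=q^0(0)\cdots q^0(k-1)$ is real, and it vanishes exactly when $k>j$.

The number $\dot\varepsilon=4iam$ lies in $i\R$. So does $\dot\Lambda_l$, because $\Lambda_l$ is real on $i\R$. By \eqref{b}, $\re\dot q(j)=2M(2l+1)$. Differentiating the recurrence \eqref{formal} and taking real parts, we find
$$
\re\dot d_{j+1}=2M(2l+1)\,d_j(0),\qquad \re\dot d_{k+1}=q^0(k)\,\re\dot d_k\quad(k>j).
$$
Hence $\dot d_k\ne0$ for all $k>j$.

(iii) We keep this notation, with $\delta=2s$. The ratios $\beta_k=d_{k+1}/d_k$ satisfy
$$
\beta_k=q(k)-\varepsilon k(k-1+\mu)/\beta_{k-1}.
$$
Choose $K\ge j+2$ so that for $k\ge K$ and all small $\sigma$
$$
|q(k)|\ge\tfrac34k^2,\qquad|\varepsilon k(k-1+\mu)|\le\tfrac14k^2 .
$$
Both $d_K$ and $d_{K-1}$ have a simple zero at $\sigma=0$, so $\beta_{K-1}$ has a finite nonzero limit as $\sigma\to0$. It follows that $\beta_K\to q^0(K)$, and $|\beta_K|\ge K^2/2\ge1$ for small $\sigma>0$. By induction $|\beta_k|\ge k^2/2$ for all $k\ge K$. The ratio test gives (iii). \hfill$\Box$

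\medskip
We say that a function of $p>0$ is {\it flat} if it is $O(p^N)$ as $p\to0$ for every $N$. The next lemma is the main step. It turns one asymptotic relation into two exact ones.

\begin{lemma}\label{flat}
If $I(\sigma_m+p)$ is flat for some mode, then $J_1=J_2=0$ in $\mathcal V$ for that mode.
\end{lemma}

\noindent{\it Proof}. If $am\ne0$, then $I$ is holomorphic at $\sigma_m$, so flatness gives $I=0$ in $\mathcal V_+$. If $am=0$, then $\sigma_m=0$. In both cases $I(p)$ is flat.

Formulas \eqref{Rh} and \eqref{J} extend $h$ and $I$ to the Riemann surface of $\log\sigma$ over a small punctured disc about $0$. Put $\alpha_1(\sigma)=h(1)$ and $\alpha_2(\sigma)=Dh(1)$. By Lemma \ref{growth}\,(i),
\begin{equation}\label{poly}
|\alpha_1(\sigma)|+|\alpha_2(\sigma)|+\|I(\sigma)\|\le C|\sigma|^{-C},\qquad0\le\arg\sigma\le4\pi .
\end{equation}
The function $\log\|I\|$ is subharmonic in the variable $\log\sigma$. Consider the rectangle given by $\big|\log|\sigma|-\log p\big|\le1$ and $0\le\arg\sigma\le4\pi$. The harmonic measure of its side $\arg\sigma=0$ at its centre is a number $\vartheta\in(0,1)$ independent of $p$. The two-constants theorem gives
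$$
\|I(pe^{2\pi i})\|\le(C_Np^N)^\vartheta\,(C'p^{-C})^{1-\vartheta}\quad\mbox{for every }N .
$$
So $I(pe^{2\pi i})$ is flat as well. Since $J_1$ and $J_2$ are single-valued, we have the system
\begin{equation}\label{system}
\begin{split}
\alpha_1(p)J_1(p)+\alpha_2(p)J_2(p)&=I(p),\\
\alpha_1(pe^{2\pi i})J_1(p)+\alpha_2(pe^{2\pi i})J_2(p)&=I(pe^{2\pi i}).
\end{split}
\end{equation}

We estimate its determinant from below. The parameters $q$ and $\varepsilon$ in \eqref{caseI} are single-valued functions of $\sigma$. Passing to the next sheet therefore replaces $\widetilde Y(y)$ by $\widetilde Y_*(y)=\widetilde Y(ye^{-2\pi i})$. By \eqref{Rh}, the determinant of \eqref{system} equals $-\mathcal W(1/(2p))$, where
$$
\mathcal W=\widetilde Y\,E\widetilde Y_*-\widetilde Y_*\,E\widetilde Y .
$$
Abel's formula for \eqref{Yeq} reads
$$
\mathcal W(y)=\mathcal W(1)\,y^{-q_1}\exp\big(y^{-1}-1-\varepsilon(y-1)\big).
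$$
At $y=1/(2p)$ we have $\varepsilon y=\kappa$, so the argument of the exponential stays bounded as $p\to0$. By Lemma \ref{Ylem}\,(ii), $\mathcal W(1)$ is a holomorphic function of $\sigma$ in a full neighbourhood of $0$. By Lemmas \ref{Ylem}\,(iii) and \ref{coef}\,(iii) it is not identically zero. Hence the modulus of the determinant is at least $cp^{C}$ for small $p$, with some $c,C>0$.

Cramer's rule and \eqref{poly} now show that $J_1(p)$ and $J_2(p)$ are flat. Being holomorphic in $\mathcal V$, they vanish identically. \hfill$\Box$

\begin{lemma}\label{zero}
If $J_1=J_2=0$ near $\sigma=0$ for every mode, then $\psi=0$.
\end{lemma}

\noindent{\it Proof}. Fix $m$, a point $\sigma\notin Z$ with $\re\sigma>\max\{c_2,c_*\}$, and an eigenpair of $A(\sigma)$. Let $u$ and $f$ be as in Lemma \ref{sep}. By Lemma \ref{ang}\,(ii) and analytic continuation, $J_1=J_2=0$ for this eigenpair.

Let $u^*$ be the solution of $Lu^*=f$ that vanishes for $x\le x_1$. By \eqref{green}, $B(u^*,h_j)=J_j=0$ for $x\ge x_2$ and $j=1,2$. Since $h_1$ and $h_2$ are independent, $u^*=0$ for $x\ge x_2$. Theorem \ref{direct}\,(ii) applies to $w=u-u^*$ and gives $u=u^*$. Thus $P\Pi_m\Psi(\sigma,r,\cdot)=0$ for $r\notin[r_1,r_2]$ and every eigenpair. Lemma \ref{ang}\,(ii) yields $\Pi_m\Psi(\sigma,r,\cdot)=0$ for these $r$. The set $Z$ is countable and $m$ is arbitrary, so uniqueness for the Laplace transform gives
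\begin{equation}\label{shell}
{\rm supp}\,\psi\subset\{r_1\le r\le r_2\}.
\end{equation}

In local trivializations the operator $\T$ has analytic coefficients. Holmgren's theorem \cite[Theorem 8.6.5]{Hor} says that a solution vanishing on one side of a non-characteristic hypersurface vanishes near that hypersurface. For $\epsilon>0$ and $T>\epsilon^{-1}(r_2-r_1)^{1/2}$ put
$$
\Phi=r-\epsilon^2(\tau-T)^2,\qquad \mathcal S={\rm supp}\,\psi\cap\{\Phi\ge r_1\}.
$$
By \eqref{shell}, $\mathcal S$ is a compact subset of $\{\tau>0,\ r>M\}$, and on it $d\Phi=dr+O(\epsilon)\,d\tau$. The principal symbol of $\T$ at $dr$ is $x^2\ge x_1^2$. So $d\Phi$ is non-characteristic on $\mathcal S$ if $\epsilon$ is small, independently of $T$. If $\mathcal S$ were nonempty, a maximum point of $\Phi$ on $\mathcal S$ would contradict Holmgren's theorem. Hence $\mathcal S$ is empty, and the support of $\psi$ does not meet $\{\tau=T\}$. This holds for all large $T$, and Theorem \ref{direct}\,(iii) gives $\psi=0$. \hfill$\Box$

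\subsection{Solution of P1}

\begin{theorem}\label{main}
Let $M>0$, $|a|\le M$ and $s\in\Z$. Let $\psi$ solve \eqref{e1}, \eqref{e2} with data from afar that are not identically zero. Then there is an integer $n\ge0$ such that
\begin{equation}\label{blow}
\limsup_{v\to\infty}\;v^{\,n-k}\,\|\partial_r^k\psi(v,M,\cdot)\|_{L_2(\Sph)}=\infty\qquad\mbox{for every }k\ge n .
\end{equation}
In particular, the zero data are the only data from afar for which all $N_k$ are bounded.
\end{theorem}

\noindent{\it Proof}. By Lemmas \ref{zero} and \ref{flat}, there is a mode for which $I(\sigma_m+p)$ is not flat. Choose an integer $n_0\ge0$ with
\begin{equation}\label{notflat}
\limsup_{p\to0+}\;p^{-n_0}\|I(\sigma_m+p)\|=\infty .
\end{equation}
Below, all functions are evaluated at $\sigma=\sigma_m+p$ with small $p>0$, so that $\kappa=2(M^2+a^2)p$.

We compute $W=B(R,h)$ at $x=1$. Lemma \ref{growth}\,(i) bounds $R$ and $DR$ by a power of $1/p$. It does the same for $h$ and $Dh$ if $am=0$, while for $am\ne0$ these two are bounded. Hence $|W|\le Cp^{-n_1}$ for some integer $n_1\ge0$. Put $n=n_0+n_1+2$.

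Suppose that \eqref{blow} fails for some $k\ge n$. Then $N_k(v)=O(v^{k-n})$, and \eqref{Uk} gives $\|U_k\|\le Cp^{n-k-1}$. By Lemma \ref{coef}\,(i) and (ii), $|d_k|\ge cp$ with some $c>0$. Lemma \ref{key} now yields
$$
\|I\|\le C\,p^{-1}\cdot p^k\cdot p^{-n_1}\cdot p^{n-k-1}=Cp^{n_0}.
$$
This contradicts \eqref{notflat}. \hfill$\Box$

\medskip\noindent
{\bf Remark 1}. The integer $n$ found in the proof depends on the solution through the order of vanishing of $I$ at $\sigma_m$. Replacing $\psi$ by its derivative along the horizon Killing field $\partial_v+a(M^2+a^2)^{-1}\partial_\phi$ multiplies $I$ by $\sigma-\sigma_m$, so this order can be arbitrarily large. The proof uses both inequalities $r_1>M$ and $r_2<\infty$, which make $J_1$ and $J_2$ holomorphic near the imaginary axis. We do not assert \eqref{blow} for all data that reach the horizon.

\subsection{Solution of P2}

Let $am\ne0$. By \eqref{b}, for the mode $(l,m)$ the roots of $b$ at $\sigma=\sigma_m$ are $s-\frac12+2iM\omega_m\pm\nu_{lm}$, where
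\begin{equation}\label{nu}
\nu_{lm}^2=\big(s-\tfrac12\big)^2+\Lambda_l(\sigma_m)-4M^2\omega_m^2-2am\omega_m\in\R,\qquad\re\nu_{lm}\ge0 .
\end{equation}
For $s=0$ and $a=M$, the number $\frac12+\nu_{lm}$ is the conformal weight of \cite{CGZ}. We denote by $I_{lm}$ the value of $I$ at $\sigma_m$. By \eqref{lap} and \eqref{WI} it is an explicit integral of the initial data.

\begin{theorem}\label{rates}
Let $\psi$ solve \eqref{e1}, \eqref{e2} with data from afar. Assume that $am\ne0$, $\nu_{lm}\ne0$ and $I_{lm}\ne0$ for some mode. Then
\begin{equation}\label{rate}
\limsup_{v\to\infty}\;v^{\,s+\frac12+\re\nu_{lm}-k}\,N_k(v)>0
\end{equation}
for every integer $k\ge0$ with $k>s-\frac12+\re\nu_{lm}$.
\end{theorem}

\noindent{\it Proof}. Put $\gamma=s-\frac12+\re\nu_{lm}$, and let $\sigma=\sigma_m+p$ with $p\to0+$. Lemma \ref{growth}\,(ii) applies to $R$, and $h$, $Dh$ are bounded at $x=1$. Hence $|W|\le Cp^{-\gamma}$.

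If \eqref{rate} fails, then $N_k(v)=o(v^{k-\gamma-1})$. Since $k>\gamma$, this implies $\|U_k\|=o(p^{\gamma-k})$. By Lemma \ref{coef}\,(i), $d_k$ has a nonzero limit. Lemma \ref{key} gives
$$
\|I\|\le C\,p^k\,p^{-\gamma}\,\|U_k\|=o(1).
$$
Thus $I_{lm}=0$, contrary to the assumption. \hfill$\Box$

\begin{corollary}\label{generic}
Let $M/2<|a|\le M$ and $s\in\Z$. The space of data from afar has a closed subspace of infinite codimension outside which
\begin{equation}\label{cgz}
\limsup_{v\to\infty}\;v^{\,s+\frac12-k}\,N_k(v)>0\qquad\mbox{for all }k\ge\max\{0,s\}.
\end{equation}
\end{corollary}

\noindent{\it Proof}. Take $l=|m|\ge|s|$. By the min-max principle, $\Lambda_l(\sigma_m)\le\lambda_l+a^2\omega_m^2+2|sa\omega_m|$. Inserting this in \eqref{nu} we get
$$
\nu_{lm}^2\le\frac{M^2(M^2-4a^2)}{(M^2+a^2)^2}\,m^2+(1+|s|)|m|+\frac14 .
$$
The right-hand side is negative for $|m|\ge m_0$, with some $m_0$. For such modes $\nu_{lm}\ne0$ and $\re\nu_{lm}=0$. By Theorem \ref{rates}, \eqref{cgz} holds unless $I_{|m|m}=0$ for all $|m|\ge m_0$.

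Each $I_{|m|m}$ is a continuous linear function of $(g_0,g_1)$ that depends only on their components in $H_m$. It remains to see that none of these functions is zero. Let $S$ span the range of $P_{|m|}(\sigma_m)$, and let $\chi\ge0$ be a nonzero smooth function supported in $[x_1,x_2]$. For
$$
g_0=0,\qquad g_1=T_2^{-1}e^{\sigma_mr}\chi(x)\,\overline{h(x)}\,S
$$
we obtain $I_{|m|m}=S\int\chi|h|^2\,dx/x\ne0$. \hfill$\Box$

\medskip
Two cases on extremal Kerr deserve mention. For $s=-2$ and $k=0$, Corollary \ref{generic} says that for generic Teukolsky data the curvature perturbation itself grows at least like $v^{3/2}$ along a sequence of times. For $s=0$ and $k=1$ it gives the pointwise growth $v^{1/2}$ of \cite[Theorem 1.1(a)]{Gaj}, without the two alternatives allowed there.

For fixed $k$, the solutions with $N_k=o(v^{k-s-1/2})$ form a linear space. By the corollary, this space has infinite codimension in any linear class of solutions that contains those with data from afar.

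\section*{Appendix: Proof of Theorem \ref{direct}}

Let $g$ be the metric. By \eqref{T}, the covector $\xi_c=dv-c\,dr$ satisfies
$$
\rho^2g^{-1}(\xi_c,\xi_c)=a^2\sin^2\theta-2c(r^2+a^2)+c^2x^2\le-\tfrac34r^2
$$
for $\frac12\le c\le\frac32$ and $r\ge M$. By convexity it suffices to check this at the two end points. Thus $d\tau$ and $d\tau\pm\frac12dr$ are timelike, and $|dr/d\tau|\le2$ along causal curves. On the horizon $dr$ is null and $\rho^2g^{-1}(dr,d\tau)=M^2+a^2>0$. Hence $dr\le0$ on future-directed causal vectors there, and the horizon is an outflow boundary of $\mathcal D$.

Extend the coefficients to all $r\in\R$ by replacing $r$ in them with a smooth function that equals $r$ for $r\ge M$ and stays close to $M$ for $r\le M$. The resulting spacetime is globally hyperbolic, with Cauchy surfaces $\tau={\rm const}$. On such a spacetime, the Cauchy problem for a normally hyperbolic operator with smooth compactly supported data has a unique smooth solution, and its support propagates along causal curves \cite[Theorem 3.2.11]{BGP}. This gives the existence and the support property in (i).

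Let $\nabla$ be the standard connection of the line bundle over $\Sph$. In the coordinates $(\tau,r,\theta,\phi)$ put
$$
\mathcal E(\tau)=\int_M^\infty\!\!\int_{\Sph}\big(|\partial_\tau\psi|^2+|\partial_r\psi|^2+r^{-2}|\nabla\psi|^2+|\psi|^2\big)\,r^2\,d\Omega\,dr .
$$
The operator $\rho^{-2}\T$ differs from the wave operator of this connection by terms of order at most one. When expressed through $\partial_\tau$, $\partial_r$ and $r^{-1}\nabla$, all its coefficients are independent of $\tau$ and bounded together with their derivatives. The slices $\tau={\rm const}$ are uniformly spacelike.

Apply the divergence theorem to the energy-momentum tensor of $\psi$, with a unit mass term added, contracted with the future unit normal of the slices. The flux through the horizon has the favourable sign, and the bulk term is bounded by $C\mathcal E$. Gronwall's inequality gives
\begin{equation}\label{energy}
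\mathcal E(\tau)\le Ce^{2c_*\tau}\mathcal E(0)
\end{equation}
for solutions that decay exponentially in $r$, with $c_*$ depending only on $M$, $a$ and $s$. The same argument on the regions $\{r+2\tau\le{\rm const}\}$ gives uniqueness in $\mathcal D$.

The covariant derivatives of $\psi$ up to a fixed order satisfy a system with the same principal part and bounded lower order coefficients. They therefore obey \eqref{energy} with other constants. Sobolev's inequality and the bound $r\le r_2+2\tau$ on the support complete the proof of (i).

In (ii), the solution $e^{\sigma v}w=e^{\sigma\tau}e^{\sigma r}w$ has finite energy and $\mathcal E(\tau)=e^{2\tau\re\sigma}\mathcal E(0)$. For $\re\sigma>c_*$ this is compatible with \eqref{energy} only if $w=0$.

In (iii) there is no flux through the horizon, so the energy inequality also holds backward in $\tau$. Since $\mathcal E(\tau)=0$ for large $\tau$, we get $\psi=0$. \hfill$\Box$

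\begin{thebibliography}{99}

\bibitem{AAG} Y. Angelopoulos, S. Aretakis, D. Gajic, Late-time asymptotics for the wave equation on extremal Reissner--Nordstr\"om backgrounds. {\it Adv. Math.} 375 (2020), 107363.

\bibitem{Ar1} S. Aretakis, Stability and instability of extreme Reissner--Nordstr\"om black hole spacetimes for linear scalar perturbations I, II. {\it Comm. Math. Phys.} 307 (2011), 17--63; {\it Ann. Henri Poincar\'e} 12 (2011), 1491--1538.

\bibitem{Ar2} S. Aretakis, Horizon instability of extremal black holes. {\it Adv. Theor. Math. Phys.} 19 (2015), 507--530.

\bibitem{Ar3} S. Aretakis, A note on instabilities of extremal black holes under scalar perturbations from afar. {\it Class. Quantum Grav.} 30 (2013), 095010.

\bibitem{BGP} C. B\"ar, N. Ginoux, F. Pf\"affle, {\it Wave Equations on Lorentzian Manifolds and Quantization}. EMS, Z\"urich, 2007.

\bibitem{CGZ} M. Casals, S. E. Gralla, P. Zimmerman, Horizon instability of extremal Kerr black holes: nonaxisymmetric modes and enhanced growth rate. {\it Phys. Rev. D} 94 (2016), 064003.

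\bibitem{CZ} M. Casals, P. Zimmerman, Perturbations of extremal Kerr spacetime: analytic framework and late-time tails. arXiv:1801.05830.

\bibitem{CLMR} A. Castro, J. M. Lapan, A. Maloney, M. J. Rodriguez, Black hole scattering from monodromy. arXiv:1304.3781.

\bibitem{FGW} A. J. Fang, E. Giorgi, J. Wan, Wave decay and horizon instability on strongly charged extremal Kerr--Newman black holes. arXiv:2606.29956.

\bibitem{Gaj} D. Gajic, Azimuthal instabilities on extremal Kerr. arXiv:2302.06636.

\bibitem{Gaj2} D. Gajic, Charged scalar fields on Reissner--Nordstr\"om spacetimes II: late-time tails and instabilities. arXiv:2603.28861.

\bibitem{GZ} S. E. Gralla, P. Zimmerman, Critical exponents of extremal Kerr perturbations. arXiv:1711.00855.

\bibitem{Hor} L. H\"ormander, {\it The Analysis of Linear Partial Differential Operators I}, 2nd ed. Springer, Berlin, 1990.

\bibitem{Janno} J. Janno, Uniqueness of simultaneous reconstruction of general space- and time-dependent sources and initial states in fractional diffusion equations and systems from single boundary measurements. arXiv preprint, April 2026.

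\bibitem{Kato} T. Kato, {\it Perturbation Theory for Linear Operators}, 2nd ed. Springer, Berlin, 1976.

\bibitem{Leaver} E. W. Leaver, Spectral decomposition of the perturbation response of the Schwarzschild geometry. {\it Phys. Rev. D} 34 (1986), 384--408.

\bibitem{LMRT} J. Lucietti, K. Murata, H. S. Reall, N. Tanahashi, On the horizon instability of an extreme Reissner--Nordstr\"om black hole. {\it J. High Energy Phys.} 03 (2013), 035.

\bibitem{LR} J. Lucietti, H. S. Reall, Gravitational instability of an extreme Kerr black hole. {\it Phys. Rev. D} 86 (2012), 104030.

\bibitem{Olver} F. W. J. Olver, {\it Asymptotics and Special Functions}. Academic Press, New York, 1974.

\end{thebibliography}

\end{document}
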